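# Strongly Polynomial Linear Programming Under Implicit Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear programs in combinatorial optimization often have exponentially many constraints, with small integer coefficients and arbitrary right-hand sides. They are typically solved by the ellipsoid method, using a subroutine that returns a most violated constraint. The number of steps then depends on the encoding length of the right-hand sides. We remove this dependence. For $n$ variables and integer coefficients of absolute value at most $k$, we give a Las Vegas algorithm that finds exact primal and dual solutions with an expected number of oracle calls and arithmetic operations polynomial in $n$ and $k$. We prove that randomization is necessary: deterministic algorithms need $2^{\Omega(n)}$ calls when $k=1$. We also prove that $\Omega(k)$ calls are needed when $n=2$. We apply the algorithm to the intersection of any number of polymatroids, to the configuration program under demand queries, and to minimum cost sampling designs.

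## 1 Introduction

Our concern is the linear program

$$
\max\ c\cdot x\quad\text{subject to}\quad a\cdot x\le b_a\ \ (a\in A),\qquad A\subseteq\{-k,\dots,k\}^n, \tag{1}
$$

whose constraints are too numerous to list. The vectors $a$ describe combinatorial objects, such as cuts, bundles or samples, so that $k$ is small. The rational numbers $c_i$ and $b_a$ describe costs, capacities or valuations, and are unrestricted. The constraints are reached through a *most violated constraint oracle*. Given $x$, it either reports that $x$ is feasible or returns a pair $(a,b_a)$ maximizing $a\cdot x-b_a$. This is what one obtains when separation is performed by a minimum cut, a submodular minimization or a demand query. It is also the pricing step of column generation for the dual of (1).

We ask whether (1) can be solved in a number of steps that depends on neither $b$ nor $c$.

### 1.1 Review of Methods to Remove Dependence on the Data

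Three lines of work bear on this question.

The first treats explicit programs. Tardos (1986) solves (1) with a number of operations polynomial in the size of the constraint matrix, for all $b$ and $c$. Vavasis and Ye (1996) extend this to real matrices with a suitable condition number, and a recent preprint (arXiv:2612.15390) announces a strongly polynomial algorithm for every explicit linear program. These bounds are polynomial in the number of constraints, which is exponential here.

The second treats implicit programs and removes the dependence on the objective. Frank and Tardos (1987) replace $c$ by an equivalent short vector, after which the ellipsoid method applies (Grötschel, Lovász and Schrijver, 1988). Dadush, Végh and Zambelli (2022) find exact primal and dual solutions with $O(n^2\log(n/\delta))$ separation calls, where the condition number $\delta$ depends on both $A$ and $b$. They also show that a condition number of $A$ alone cannot suffice if the oracle may return any violated constraint. Jiang (2023) minimizes convex functions in a strongly polynomial number of calls when the minimizers have small encoding length, which fails for general $b$.

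The third uses more than oracle access. Norton, Plotkin and Tardos (1992) obtain strongly polynomial algorithms in fixed dimension by simulating the separation algorithm parametrically. Special structure suffices for submodular flows (Fujishige, Röck and Zimmermann, 1989).

To our knowledge, the case of an implicit matrix together with an arbitrary right-hand side has remained open, even for $k=1$. We settle it for the most violated constraint oracle. Tardos's theorem extends to this setting for randomized algorithms and does not extend for deterministic ones.

The difficulty is that the slacks of the constraints at the optimum may occupy exponentially many widely separated scales. A weakly polynomial method must pass through these scales one at a time. We skip scales by drawing a random sample of constraints and solving the sampled program exactly, as in Clarkson (1995). Clarkson's sampling requires a list of the constraints, whereas our oracle selects constraints with unknown and unequal probabilities. We therefore design a distribution of query points and measure progress under that distribution. The analysis uses the isolation lemma of Mulmuley, Vazirani and Vazirani (1987), in a version for linear forms in the manner of Klivans and Spielman (2001). Random perturbation is used in a related way by Kalai and Vempala (2005) to keep an optimizer stable.

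We construct the algorithm in Section 2 and state its guarantee in Section 3. Section 4 gives the lower bounds and Section 5 the applications. A discussion follows in Section 6. All proofs of theorems are in the Supplementary Material, Sections S1–S4.

## 2 Skipping Scales by Random Probing

We count arithmetic operations, comparisons, random bits and oracle calls. An algorithm is *strongly polynomial* if two conditions hold:

- this count is polynomial in $n$ and $k$, in expectation if the algorithm is randomized;
- every number it produces has encoding length polynomial in $n$, $k$ and the largest encoding length of a datum.

We are given a number $M\ge1$ with $|b_a|\le M$ for all $a$. If a vector $a$ occurs with several right-hand sides, only the smallest can be most violated, so we discard the others. Throughout, $\|\cdot\|$ is the maximum norm.

### 2.1 Subroutines

We use four published results.

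**(T1)** (Tardos, 1986.) An explicit linear program can be solved with a number of operations polynomial in the encoding length of its constraint matrix, on numbers of length polynomial in the input length.

**(T2)** (Frank and Tardos, 1987.) Given $t\in\mathbb Q^d$ and an integer $N\ge2$, one can find $\bar t\in\mathbb Z^d$ with $\|\bar t\|\le 2^{4d^3}N^{d(d+2)}$ such that $\operatorname{sign}(\bar t\cdot z)=\operatorname{sign}(t\cdot z)$ for all $z\in\mathbb Z^d$ with $\|z\|_1\le N-1$. This takes $\operatorname{poly}(d,\log N)$ operations, on numbers of polynomial length.

**(T3)** (Grötschel, Lovász and Schrijver, 1988, Theorem 4.3.13.) Suppose a convex function on $\mathbb R^n$ can be evaluated to any requested accuracy and has a minimizer of norm at most $\Delta$. Then a point within $\epsilon$ of the minimum value can be found in oracle time polynomial in $n$, $\log\Delta$ and $\log(1/\epsilon)$.

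**(T4)** (Dyer, Frieze and Kannan, 1991; see also Kannan, Lovász and Simonovits, 1997.) Let $K$ be a convex body, given by a membership oracle, with $[-1/r,1/r]^n\subseteq K\subseteq[-r,r]^n$. In oracle time polynomial in $n$, $\log r$ and $1/\epsilon$, one can generate a rational point that can be coupled with a uniform point of $K$ so that the two are within distance $\epsilon$ with probability at least $1-\epsilon$.

We apply (T3) and (T4) only to normalized problems whose parameters have length $\operatorname{poly}(n,k)$. Their bit operations can therefore be included in our count.

### 2.2 Reduction to a Sharp Minimum

Given $\theta\in\mathbb Q^n$, put $g_a=a-\theta$ and

$$
F(x)=\max_{a\in A}\,(g_a\cdot x-b_a).
$$

Call $B\subseteq A$ *enclosing* if $\theta\in\operatorname{conv}B$. A *sharp problem* is an instance in which $A$ is enclosing and, for a known integer $\Delta$,

$$
\max_{a\in B}g_a\cdot w\ \ge\ \|w\|/\Delta\qquad\text{for every enclosing }B\text{ and every }w\in\mathbb R^n. \tag{2}
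$$

Its oracle returns a pair $(a,b_a)$ attaining $F(x)$. A solution consists of a minimizer of $F$ and an enclosing set of constraints that attain the maximum there.

**Theorem 1.** *Program (1) reduces, deterministically and in strongly polynomial time, to one sharp problem with the same $n$ and $k$. In that problem, $\Delta$ and each coordinate of $\theta$ have encoding length $O(n^3\log(2nk))$. Each call to its oracle costs one call to the oracle of (1).*

The proof, in Section S1, combines an exact penalty with (T2). Property (2) makes the minimum of $F$ sharp. It says nothing about how close the inactive constraints are to being active.

### 2.3 The Algorithm

Let $\Lambda=2nk$, so that $\|g_a\|_1\le\Lambda$. Let $J$ be the least power of two with $2^J\ge4\Lambda\Delta$, and set

$$
m=50n^3J\lceil\log_2 4k\rceil,\qquad
\eta=\frac1{64n^2\Lambda},\qquad
\gamma=\frac{\eta}{100m\Lambda},\qquad
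\epsilon=\frac{\gamma}{10\Lambda},\qquad
T=\frac{180nJm}{\gamma}.
$$

The numbers $J,m,T,1/\eta,1/\gamma,1/\epsilon$ are all polynomial in $n$ and $k$.

By (2), $F$ has a unique minimizer $x^*$. We write $F^*=F(x^*)$. For enclosing $B$, let $x_B$ and $v_B$ be the minimizer and the minimum of $\max_{a\in B}(g_a\cdot x-b_a)$, and put

$$
\Gamma_B=F(x_B)-v_B .
$$

Since $v_B\le F^*$, we have $0\le F(x_B)-F^*\le\Gamma_B$.

The algorithm maintains a point $x_0$, a number $\Gamma\ge F(x_0)-F^*$, and a scale $\sigma$. Initially $x_0=0$ and $\Gamma=\sigma=2M$. This is valid because $F(0)\le M$ and $F^*\ge-M$. Each round has four steps.

1. **Refine.** Starting from $x_0$, use (T3) to find $\hat x$ with $\|\hat x-x^*\|\le\epsilon\sigma$.

2. **Probe.** Set $B=\varnothing$ and $\hat Q=\{w:F(\hat x+\sigma w)\le F(\hat x)+\sigma\}$. Repeat the following $m$ times, independently.
   - Draw $q,q'$ from $\hat Q$ by (T4), with accuracy $\epsilon$.
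   - Draw $j$ uniformly from $\{0,\dots,J-1\}$, and $\xi$ uniformly from $[-1,1]^n$ to precision $\epsilon$.
   - Form
   $$
   y=2^{-j}\Big(q+\frac{q-q'}{n}\Big)+\eta\,\xi . \tag{3}
   $$
   - If $F(\hat x+\sigma y/2)\le F(\hat x)+2\sigma$, add to $B$ the constraint returned by the oracle at $\hat x+\sigma y$.

3. **Solve.** Use (T1) to test whether $B$ is enclosing and, if so, to compute $x_B$ and $\Gamma_B$. If $\Gamma_B=0$, return $x_B$ and the constraints of $B$ active there.

4. **Rescale.** If $B$ is enclosing and $2^{-J}\Gamma_B<\sigma/2$, replace $(x_0,\Gamma,\sigma)$ by $(x_B,\Gamma_B,2^{-J}\Gamma_B)$. Otherwise halve $\sigma$.

After $4(T+1)$ rounds without termination, the algorithm restarts.

Each ingredient of (3) has its own role. The term $(q-q')/n$ pushes the probe slightly outside the level set, so that the selected constraints surround $x^*$. The factor $2^{-j}$, together with the acceptance test, brings the probe back to where $F-F^*$ is of order $\sigma$. The term $\eta\xi$ separates the selected constraint from its competitors.

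## 3 Strongly Polynomial Termination

### 3.1 Set-up

Let $s_a=F^*-(g_a\cdot x^*-b_a)\ge0$ be the slack of constraint $a$ at the optimum. For $\sigma>0$, define

$$
F_\sigma(w)=\frac{F(x^*+\sigma w)-F^*}{\sigma}=\max_{a\in A}\Big(g_a\cdot w-\frac{s_a}{\sigma}\Big).
$$

The constraints with zero slack form an enclosing set, by optimality of $x^*$. Hence

$$
\|w\|/\Delta\le F_\sigma(w)\le\Lambda\|w\|,\qquad F_{\sigma/2}(w)=2F_\sigma(w/2),\qquad F_{\sigma'}\le F_\sigma\ \text{ for }\sigma'\le\sigma. \tag{4}
$$

Let $Q_\sigma=\{w:F_\sigma(w)\le1\}$ and let $V_\sigma$ be its volume. These bodies grow as $\sigma$ decreases, and they lie between $[-1/\Lambda,1/\Lambda]^n$ and $[-\Delta,\Delta]^n$.

An *ideal probe* is the vector (3) with $q,q'$ exactly uniform on $Q_\sigma$ and $\xi$ exactly uniform on $[-1,1]^n$. Write $\mu_\sigma$ for its law. We measure progress by

$$
\Phi(\sigma)=\int H_\sigma\,d\mu_\sigma-12\ln V_\sigma,\qquad H_\sigma=\min(F_\sigma,6). \tag{5}
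$$

The algorithm never computes $\Phi$.

### 3.2 Main Result

We collect the conditions on (1).

**(A1)** (Small coefficients.) $A\subseteq\{-k,\dots,k\}^n$, with $k\ge1$ known.

**(A2)** (Maximum violation.) The oracle returns a most violated constraint, with ties broken arbitrarily.

**(A3)** (Known magnitude.) A number $M\ge\max(1,\max_a|b_a|)$ is given.

Condition (A3) places no restriction on the size of $b$, since the operation count does not depend on $M$. Without some such bound, an unbounded program could not be distinguished from one with a very distant constraint.

**Theorem 2.** *Suppose (A1)–(A3) hold. There is a strongly polynomial Las Vegas algorithm that decides whether (1) is infeasible, unbounded or has a finite optimum. In the last case it returns an optimal solution, together with an optimal dual solution supported on at most $n+1$ constraints. Its expected number of oracle calls and operations is polynomial in $n$ and $k$, uniformly in $b$, $c$ and $M$.*

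The proof shows that, with probability at least $1/2$, a round either terminates or jumps below the slack of a non-negligible fraction of the constraints that probes select. Those constraints then cease to attain the maximum at their probes, and $\Phi$ falls by an inverse polynomial amount. The range of $\Phi$ is polynomial for every $b$. We give four enabling lemmas in Section S2 and complete the proof in Section S3.

## 4 Lower Bounds

Both lower bounds concern the minimization of $f(x)-\theta\cdot x$, where $f(x)=\max_{a\in A}(a\cdot x-b_a)$ and the oracle returns a maximizing pair. This is the instance of (1) that maximizes $\theta\cdot x-t$ subject to $a\cdot x-t\le b_a$. The oracle of that instance gives no more information than the oracle for $f$.

**Theorem 3.**

*(i) Let $A=\{0,1\}^n$, $\theta=(\frac12,\dots,\frac12)$ and $M=n+2$. Every deterministic algorithm that computes the minimum value for all rational $b$ makes at least $2^{n-1}$ oracle calls on some instance.*

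*(ii) Let $n=1$, $A=\{\pm1,\dots,\pm k\}$, $\theta=0$ and $M=2k$. For every randomized algorithm making fewer than $k$ calls, there is an instance on which it finds the minimizer with probability at most $1/10$.*

Both statements allow unlimited computation between calls. Part (i) and Theorem 2 give an exponential separation between deterministic and randomized algorithms. Part (ii) shows that the dependence on $k$ cannot be made polynomial in $\log k$, as it is for explicit programs. The proof is in Section S4.

## 5 Applications

### 5.1 Intersection of Polymatroids

Let $\rho_1,\dots,\rho_r$ be rational polymatroid rank functions on $\{1,\dots,n\}$, given by value oracles. Consider maximizing $c\cdot x$ subject to $x\ge0$ and

$$
\sum_{i\in S}x_i\le\rho_l(S)\qquad\text{for all }S\text{ and }l .
$$

A most violated constraint is found by $r$ submodular minimizations, each of which is strongly polynomial (Grötschel, Lovász and Schrijver, 1988). The ranks of the ground set supply $M$.

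Theorem 2 therefore solves this program in expected strongly polynomial time, with a count that is also polynomial in $r$. Explicit side constraints with small integer coefficients may be added. The case $r=2$ without side constraints is a submodular flow problem. We know of no earlier strongly polynomial bound for $r\ge3$ and arbitrary rank values.

### 5.2 The Configuration Program

Let bidders $i$ have monotone rational valuations $v_i$ on sets of items, with $v_i(\varnothing)=0$. The dual of the configuration program minimizes $\sum_iu_i+\sum_jp_j$ subject to $p\ge0$ and

$$
u_i+\sum_{j\in S}p_j\ge v_i(S)\qquad\text{for all }i\text{ and }S .
$$

One demand query and one value query per bidder give a most violated constraint. If some prices are negative, we query at their positive parts and add the negatively priced items to the demanded bundle.

The ellipsoid method solves this program with a number of queries polynomial in the bit length of the valuations (Nisan and Segal, 2006; Blumrosen and Nisan, 2009). By Theorem 2, an expected number of queries polynomial in the numbers of bidders and items alone suffices.

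### 5.3 Minimum Cost Sampling Designs

Let each admissible sample $S\subseteq\{1,\dots,n\}$ have a cost $C(S)$, with a known bound on $|C|$. We seek the cheapest distribution on samples with prescribed inclusion probabilities $\pi_i$, as in controlled selection (Rao and Nigam, 1990). This is the dual of maximizing $\pi\cdot x+t$ subject to $\sum_{i\in S}x_i+t\le C(S)$.

Theorem 2 finds an optimal design, or shows that no design has these inclusion probabilities. It uses an expected $\operatorname{poly}(n)$ minimizations of $C(S)-\sum_{i\in S}x_i$, whatever the costs and the $\pi_i$.

## 6 Discussion

We have shown that implicit linear programs with small integer coefficients can be solved in a number of steps independent of the objective and the right-hand sides. The result requires randomization and polynomial dependence on $k$, and we have shown that neither requirement can be removed.

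The polynomial is large. Our bound on the number of rounds is $n^{20}k^2$ up to logarithmic factors, and we have not tried to reduce it. The proof also uses exact maximization of the violation, and we do not know what can be achieved with approximate maximization. Finally, Theorem 3(i) concerns black-box access. It does not exclude deterministic strongly polynomial algorithms for structured problems such as that of Section 5.1.

## Supplementary Material

Sections S1–S4 contain the proof of Theorem 1, the enabling lemmas for Theorem 2, the proof of Theorem 2, and the proof of Theorem 3.

### S1 Proof of Theorem 1

Put $d=n+1$ and $D=d!\,k^d$. The number $D$ bounds every determinant of order at most $d$ with entries in $[-k,k]$.

**Bounding the region.** By Cramer's rule, every minimal face of the feasible region of (1) contains a point of norm at most $DM$. Add the constraints $\pm x_i\le2DM$ and $0\cdot x\le0$, keeping the smaller right-hand side if a vector is repeated. Call the result the *boxed program*. It is feasible exactly when (1) is.

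For the rest of this section, $A$ denotes the enlarged set and

$$
f(x)=\max_{a\in A}(a\cdot x-b_a)\ge0 .
$$

A maximizing pair is found by comparing one answer of the original oracle with the added constraints. All right-hand sides are bounded by $2DM$.

**Exact penalty.** Let $\delta=1/(2nD(1+\|c\|_1))$ and $\theta^0=\delta c$. Since $\|\theta^0\|_1<1$, the point $\theta^0$ is interior to $\operatorname{conv}A$. Suppose we have found a minimizer $x^*$ of $f(x)-\theta^0\cdot x$. Suppose also that we have convex weights $\lambda_a$, on at most $d$ constraints attaining $f(x^*)$, with $\sum\lambda_aa=\theta^0$.

If the boxed program is feasible, it has an optimum $x^\circ$ and a basic optimal dual solution $\omega$ with $\|\omega\|_1\le nD\|c\|_1$. For every $x$,

$$
c\cdot(x-x^\circ)=\sum_a\omega_a(a\cdot x-b_a)\le\|\omega\|_1f(x).
$$

Hence

$$
f(x)-\theta^0\cdot x\ \ge\ -\theta^0\cdot x^\circ+f(x)/2 .
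$$

Comparison with $x=x^\circ$ gives $f(x^*)=0$. Conversely, $f(x^*)=0$ means that $x^*$ is feasible. So (1) is infeasible exactly when $f(x^*)>0$.

If $f(x^*)=0$, then $x^*$ and $\lambda/\delta$ are primal and dual optimal for the boxed program, by complementary slackness. There are two cases.

- If $\lambda$ gives no weight to an added constraint $\pm x_i\le2DM$, then both solutions are optimal for (1). Any weight on the zero vector may be dropped.
- If it gives positive weight to such a constraint, then (1) is unbounded. Otherwise (1) would have an optimum strictly inside the box, contradicting complementary slackness.

It remains to find $x^*$ and $\lambda$.

**Perturbation.** Apply (T2) to $t=(\theta^0,1)$ with $N=dD+1$, and put

$$
t'=N^d\,\bar t+(1,N,\dots,N^{d-1}).
$$

Let $z$ be a nonzero integer vector with $\|z\|_1\le dD$. Then $z\cdot(1,N,\dots,N^{d-1})$ is nonzero and has absolute value less than $N^d$. Therefore

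$$
z\cdot t'\ne0,\qquad\text{and}\qquad \operatorname{sign}(z\cdot t')=\operatorname{sign}(z\cdot t)\ \text{ whenever }z\cdot t\ne0 . \tag{6}
$$

In particular $t'_d>0$. Define

$$
\theta=(t'_1,\dots,t'_n)/t'_d,\qquad \Delta=dD^2t'_d .
$$

These have the stated encoding lengths.

A hyperplane spanned by points of $A$ has an equation $z\cdot(x,1)=0$ in which $z$ is a vector of cofactors, so $\|z\|_1\le dD$. By (6), $\theta$ lies on no such hyperplane. Applying (6) to the facets of $\operatorname{conv}A$ shows that $\theta\in\operatorname{conv}A$.

**Verification of (2).** Let $B$ be enclosing. By Carathéodory's theorem, $\theta$ lies in the hull of an affinely independent set $B'\subseteq B$. Since $A$ is full-dimensional and $\theta$ avoids the hyperplanes above, $|B'|=d$.

Let $W$ be the matrix with columns $(a,1)$ for $a\in B'$. The barycentric coordinates of $\theta$ are the entries of $W^{-1}t'/t'_d$. They are positive, and hence at least $1/(Dt'_d)$.

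Fix $w$ and put $h=\max_{a\in B'}g_a\cdot w$. The barycentric average of the numbers $g_a\cdot w$ is zero, so $h\ge0$ and $|g_a\cdot w|\le Dt'_dh$ for $a\in B'$. These numbers are the entries of $W^{\mathsf T}(w,-\theta\cdot w)$, and the entries of $W^{-1}$ are at most $D$ in absolute value. Thus $\|w\|\le dD^2t'_dh$, which proves (2).

**Recovery.** A solution of the sharp problem gives a point $x^*$ and an enclosing set of active constraints. From this set we extract $B'$ as above, using (T1).

Apply (6) to the rows of the adjugate of $W$. A negative entry of $W^{-1}t$ would force a negative entry of $W^{-1}t'$. So $\lambda=W^{-1}t$ is nonnegative. It expresses $\theta^0$ as a convex combination of constraints attaining $f(x^*)$, and hence $x^*$ also minimizes $f(x)-\theta^0\cdot x$. ∎

### S2 Enabling Lemmas for Theorem 2

The first lemma shows that an enclosing set with small slacks permits a jump to their scale.

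**Lemma 4.** *If $B$ is enclosing and $s_a\le\tau$ for all $a\in B$, then $2^{-J}\Gamma_B\le\tau/2$.*

*Proof.* By (2), for every $x$,

$$
\max_{a\in B}(g_a\cdot x-b_a)\ \ge\ F^*-\tau+\|x-x^*\|/\Delta .
$$

At $x=x_B$ the left side equals $v_B\le F^*$. Therefore $\|x_B-x^*\|\le\Delta\tau$ and $v_B\ge F^*-\tau$. It follows that $\Gamma_B\le(\Lambda\Delta+1)\tau\le2\Lambda\Delta\tau$, and $2^J\ge4\Lambda\Delta$. ∎

The second lemma shows that probes select constraints facing every direction. For fixed $\sigma$, write $\ell_a(w)=g_a\cdot w-s_a/\sigma$.

**Lemma 5.** *Fix $\sigma>0$ and $u\ne0$. With probability at least $1/(10nJ)$, an ideal probe $y$ has both of the following properties:*

- *$F_\sigma(y/2)\le3/2$;*
- *every $a$ maximizing $\ell_a(y)$ satisfies $g_a\cdot u>0$.*

*Proof.* Write $Q=Q_\sigma$, $V=V_\sigma$ and $v=q+(q-q')/n$, and assume that $u$ has Euclidean length one. Let $S$ be the $(n-1)$-dimensional volume of the projection of $Q$ along $u$, with $S=1$ if $n=1$. Let $L$ be the length of the chord of $Q$ above a point of this projection. Put $r(q')=\max\{r:q'+ru\in Q\}$. By the Cauchy–Schwarz inequality,

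$$
\mathbb E\,r(q')=\frac1V\int\frac{L^2}{2}\ \ge\ \frac{V}{2S}.
$$

Given $q'$, the point $v$ is uniform on $Q+(Q-q')/n$, whose volume lies between $V$ and $eV$. This body contains $Q+[0,r(q')/n]\,u$, whose part outside $Q$ has volume $Sr(q')/n$. Consequently

$$
\Pr\{v\in(Q+\mathbb R_+u)\setminus Q\}\ \ge\ \frac{S\,\mathbb E\,r(q')}{enV}\ \ge\ \frac1{2en}.
$$

Put $\beta=2\Lambda\eta=1/(32n^2)$. The density of $v$ is at most $1/V$, so

$$
\Pr\{v\in(1+\beta)Q\setminus Q\}\le(1+\beta)^n-1\le\frac1{16n}.
$$

With probability at least $1/(10n)$, therefore, $v$ lies in $Q+\mathbb R_+u$ and outside $(1+\beta)Q$. Fix such a $v$.

Convexity and $F_\sigma(0)=0$ give $F_\sigma(v)>1+\beta$. Since $\|v\|\le3\Delta$, we also have $F_\sigma(2^{-J}v)\le1$. Hence, for some $j\in\{0,\dots,J-1\}$, the point $w=2^{-j}v$ satisfies

$$
F_\sigma(w)>1+\beta\ge F_\sigma(w/2).
$$

The probe uses this $j$ with probability $1/J$. In that case $\|y-w\|\le\eta$, so $F_\sigma(y/2)\le1+\beta+\Lambda\eta/2\le3/2$.

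If $a$ maximizes $\ell_a(y)$, then $\ell_a(w)\ge F_\sigma(w)-2\Lambda\eta>1$. Since $\ell_a(0)\le0$, it follows that $\ell_a(v)\ge2^j\ell_a(w)>1$. But $\ell_a\le1$ on $Q$, and $v\in Q+\mathbb R_+u$. Thus $g_a\cdot u>0$. ∎

Call $y$ *isolated* if one of the numbers $\ell_a(y)$ exceeds all the others by more than $\gamma$.

**Lemma 6.** *An ideal probe fails to be isolated with probability at most $1/(100m)$.*

*Proof.* Suppose $a$ is a maximizer at $y$, and $a'\ne a$ is within $\gamma$ of it. Choose $i$ with $a_i\ne a_i'$.

With the other coordinates fixed, $F_\sigma$ is a convex piecewise linear function of the $i$th coordinate. Its slopes lie in $\{-k,\dots,k\}-\theta_i$, so it has at most $2k$ breakpoints. One breakpoint is within distance $\gamma$ of $y_i$. Otherwise $F_\sigma$ would agree with $\ell_a$ on a neighbourhood of $[y_i-\gamma,y_i+\gamma]$. This is impossible, because the slope of $\ell_{a'}$ differs by at least one, so $\ell_{a'}$ exceeds $\ell_a$ somewhere on that neighbourhood.

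Conditionally on everything except $\xi_i$, the breakpoints are fixed and $y_i$ is uniform on an interval of length $2\eta$. So the probability that $y_i$ is within $\gamma$ of a breakpoint is at most $2k\gamma/\eta$. Summing over $i$ gives $\Lambda\gamma/\eta=1/(100m)$. ∎

The last lemma shows that the volume term in (5) pays for changes in the law of the probes.

**Lemma 7.** *For $\sigma'\le\sigma$,*

$$
0\ \le\ \int(H_\sigma-H_{\sigma'})\,d\mu_\sigma\ \le\ \Phi(\sigma)-\Phi(\sigma')\ \le\ 18nJ .
$$

*Proof.* The first inequality follows from (4).

Since $Q_\sigma\subseteq Q_{\sigma'}$, the uniform laws on these bodies are at total variation distance $1-V_\sigma/V_{\sigma'}\le\ln(V_{\sigma'}/V_\sigma)$. A probe uses two such points, and $0\le H_{\sigma'}\le6$. Therefore

$$
\int H_{\sigma'}\,d\mu_{\sigma'}-\int H_{\sigma'}\,d\mu_\sigma\le12\ln(V_{\sigma'}/V_\sigma),
$$

which gives the second inequality.

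Finally, $V_{\sigma'}/V_\sigma\le(\Lambda\Delta)^n$, so $\Phi(\sigma)-\Phi(\sigma')\le6+12n\ln(\Lambda\Delta)\le18nJ$. ∎

### S3 Proof of Theorem 2

By Theorem 1, it suffices to analyze the algorithm of Section 2.3 on a sharp problem.

Any output is correct. Indeed, $\Gamma_B=0$ gives $F(x_B)=v_B\le F^*$, and the constraints of $B$ active at $x_B$ are enclosing by optimality of $x_B$.

**Cost of a round.** At all times $\sigma=2^{-i}\Gamma$ for an integer $0\le i\le J+4(T+1)$. For Step 1, consider

$$
G(w)=\frac{F(x_0+\Gamma w)-F(x_0)}{\Gamma}.
$$

By (4), its minimizer has norm at most $\Delta$. Since $|G(w)|\le\Lambda\|w\|$, we can evaluate $G$ to accuracy $\zeta$ with two oracle calls and $O(\log(2+\Lambda\|w\|/\zeta))$ bisection steps.

Use (T3) to find $w$ whose value is within $\epsilon2^{-i}/\Delta$ of the minimum, and put $\hat x=x_0+\Gamma w$. Then (4) gives $\|\hat x-x^*\|\le\epsilon\sigma$. This takes $\operatorname{poly}(n,k)$ operations.

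In Step 2, membership in $\hat Q$ is decided by evaluating $F$. Also,

$$
[-1/\Lambda,1/\Lambda]^n\subseteq\hat Q\subseteq[-2\Delta,2\Delta]^n,
$$

where the first inclusion holds because $F$ is $\Lambda$-Lipschitz and the second follows from (7) below. So (T4) takes $\operatorname{poly}(n,k)$ operations. In Step 3, the constraint matrices have encoding length $\operatorname{poly}(n,k)$, so (T1) does too.

The pair $(x_0,\Gamma)$ is either the initial pair or $(x_B,\Gamma_B)$ for some $B$. The point $x_B$ is determined by $n+1$ tight constraints, so the length of this pair is polynomial in $n$, $k$ and the length of the data, regardless of the round. Every query has the form $x_0+\Gamma w$ with $w$ of length $\operatorname{poly}(n,k)$. Thus all numbers have polynomial length.

**Coupling with ideal probes.** Condition on the history up to Step 2 of a round. Since $\|\hat x-x^*\|\le\epsilon\sigma$,

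$$
\{F_\sigma\le1-\Lambda\epsilon\}\subseteq\hat Q\subseteq\{F_\sigma\le1+2\Lambda\epsilon\}.
$$

Convexity and $F_\sigma(0)=0$ then give

$$
(1-\Lambda\epsilon)Q_\sigma\subseteq\hat Q\subseteq(1+2\Lambda\epsilon)Q_\sigma. \tag{7}
$$

The uniform laws on $\hat Q$ and $Q_\sigma$ are therefore within $3n\Lambda\epsilon$ in total variation.

By (T4), we can couple the $m$ actual probes with $m$ independent ideal probes so that every pair is within distance $4\epsilon$. The coupling fails with probability at most $2m(1+3n\Lambda)\epsilon<1/100$. By Lemma 6, all the ideal probes are isolated, except with probability at most $1/100$.

Outside these two exceptional events, consider an actual probe and its ideal partner $y$. The query point is $x^*+\sigma y'$ with $\|y'-y\|\le5\epsilon$. Each $\ell_a$ changes by at most $5\Lambda\epsilon=\gamma/2$ between $y$ and $y'$, so the oracle returns the unique maximizer at $y$. After division by $\sigma$, the difference of $F$-values in the acceptance test is within $4\Lambda\epsilon<1/2$ of $F_\sigma(y/2)$. Hence

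$$
F_\sigma(y/2)\le\tfrac32\ \Longrightarrow\ \text{the probe is accepted}\ \Longrightarrow\ F_\sigma(y/2)\le\tfrac52. \tag{8}
$$

**The sample is enclosing.** Suppose $B\subseteq A$ is nonempty and not enclosing. Let $z$ be the point of $\operatorname{conv}B$ nearest to $\theta$ in Euclidean distance. Then $u=\theta-z$ is nonzero and satisfies $g_a\cdot u\le0$ for every $a\in B$.

By Carathéodory's theorem, $z$ is also the nearest point in the hull of at most $n+1$ elements of $B$. So there is a fixed set $U$ of nonzero vectors, with

$$
|U|\le(|A|+1)^{n+1}\le(4k)^{2n^2},
$$

such that every non-enclosing $B$, including the empty set, has $g_a\cdot u\le0$ for all $a\in B$ and some $u\in U$.

By Lemma 5, the probability that some $u\in U$ has no ideal probe with the two properties in that lemma is at most

$$
|U|\exp\Big(-\frac{m}{10nJ}\Big)\le e^{-6}<\frac1{100}.
$$

Outside this event and the two earlier ones, (8) shows that the sampled set $B$ is enclosing.

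**The sampled slacks are small.** For an ideal probe $y$, let $Z(y)$ be the slack of the maximizing constraint if $y$ is isolated and $F_\sigma(y/2)\le5/2$. Let $Z(y)=0$ otherwise. This variable takes finitely many values. Define

$$
\tau=\min\{t\ge0:\ \mu_\sigma(Z>t)\le1/(10m)\}.
$$

If $\tau>0$, then $\mu_\sigma(Z\ge\tau)>1/(10m)$. Also, with probability at least $9/10$, all $m$ ideal probes have $Z\le\tau$.

Call the round *good* if this happens and none of the three earlier exceptional events occurs. A round is good with conditional probability more than $1/2$. In a good round, $B$ is enclosing and, by (8), every $a\in B$ has $s_a\le\tau$.

**Progress in a good round.** If $\tau=0$, Lemma 4 gives $\Gamma_B=0$ and the algorithm stops. Suppose instead that it continues. Then $\tau>0$, and by Lemma 4 the next scale satisfies

$$
\sigma'\le\tfrac12\min(\sigma,\tau).
$$

We claim that every $y$ with $Z(y)\ge\tau$ satisfies

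$$
H_{\sigma'}(y)\le H_\sigma(y)-\gamma. \tag{9}
$$

First suppose $F_\sigma(y)\ge6$. By (4), $F_{\sigma'}(y)\le2F_\sigma(y/2)\le5$, and (9) follows.

Now suppose $F_\sigma(y)<6$, and let $a$ be the maximizer at $y$. When the scale changes from $\sigma$ to $\sigma'$, the value of this constraint falls by

$$
s_a\Big(\frac1{\sigma'}-\frac1\sigma\Big)\ \ge\ \frac{\tau}{2\sigma'}\ \ge\ 1 .
$$

Every other constraint already had value below $F_\sigma(y)-\gamma$, and its value does not increase. This proves (9).

Lemma 7 now gives

$$
\Phi(\sigma)-\Phi(\sigma')\ \ge\ \gamma\,\mu_\sigma(Z\ge\tau)\ \ge\ \frac{\gamma}{10m}.
$$

**Conclusion.** The scale decreases in every round. By Lemma 7, $\Phi$ never increases, and its total decrease is at most $18nJ$. So between restarts there are at most $180nJm/\gamma=T$ good rounds that fail to terminate.

Each round is good with conditional probability at least $1/2$. Without restarts, the expected number of rounds would therefore be at most $2(T+1)$. By Markov's inequality, a run of $4(T+1)$ rounds terminates with probability at least $1/2$. The expected number of runs is at most two, and each run costs $\operatorname{poly}(n,k)$ operations and oracle calls. ∎

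### S4 Proof of Theorem 3

**Part (i).** An adversary fixes the numbers $b_a$ as the algorithm runs. Call $a$ *free* while $b_a$ has not been fixed. For $(p,t)\in\mathbb R^n\times\mathbb R$, the *completion at $(p,t)$* sets $b_a=a\cdot p-t$ for every free $a$. Each free constraint then has value $t+a\cdot(x-p)$ at $x$.

The adversary maintains a nonempty open set $\Omega\subseteq(-1,1)^{n+1}$ such that every completion at $(p,t)\in\Omega$ has two properties.

1. At each past query, the answer given is a maximizer, and every free constraint has strictly smaller value.
2. At $x=p$, every fixed constraint has value strictly less than $t$.

Initially $\Omega=(-1,1)^{n+1}$.

Given a query $y$, choose a rational $(p,t)\in\Omega$ at which the values of the free constraints at $y$ are distinct from one another and from those of the fixed constraints. Only finitely many hyperplanes must be avoided.

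- If the largest value belongs to a fixed constraint, answer with that constraint.
- Otherwise it belongs to a free $a$. Fix $b_a=a\cdot p-t+\delta$, where $\delta\in(0,1)$ is rational and small enough that $a$ remains the unique maximizer at $y$. Answer with $(a,b_a)$.

In either case, both properties hold at $(p,t)$ after the answer. In the second case this uses the fact that the value of $a$ has only been lowered. The remaining requirements on the completion are finitely many strict inequalities, so they hold on a neighbourhood of $(p,t)$. This neighbourhood becomes the new $\Omega$. All right-hand sides have absolute value at most $n+2$.

Each call fixes at most one constraint. After fewer than $2^{n-1}$ calls, some complementary pair $a,\mathbf 1-a$ is still free. Averaging these two constraints gives

$$
f(x)-\theta\cdot x\ge t-\theta\cdot p\qquad\text{for all }x .
$$

By the second property, equality holds at $x=p$. The minimum is thus $t-\theta\cdot p$, which is not constant on the rational points of $\Omega$. Two instances consistent with all the answers have different minima, so the algorithm is wrong on one of them.

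**Part (ii).** Let $R=70k^2$, and let $\omega_1,\dots,\omega_k$ be independent and uniform on $\{0,\dots,R-1\}$. For $1\le j\le k$, put

$$
z_j=\sum_{l=1}^{j}\omega_lR^{-l},\qquad t_j=k\sum_{l=1}^{j-1}R^{-l},\qquad f_j(x)=(k+1-j)\,|x-z_j|+t_j .
$$

The function $f=\max_jf_j$ has the required form, with $|b_a|\le2k$. The oracle breaks ties by a fixed order on $A$.

For $i>j$, we have $|z_i-z_j|<R^{-j}$ and $t_i-t_j\le2kR^{-j}$. Hence

$$
f_i(x)-f_j(x)\le3kR^{-j}-|x-z_j|. \tag{10}
$$

Moreover, $f_j(z_k)\le t_{j+1}\le t_k$ for $j<k$. Since $f\ge f_k$, the point $z_k$ is the unique minimizer of $f$.

Fix the random bits of the algorithm. We may assume that it makes exactly $k-1$ queries $x_1,\dots,x_{k-1}$ and then outputs $x_k$. Consider the simulated run in which the $j$th query is answered using only $f_1,\dots,f_j$. In this run, $x_j$ depends only on $\omega_1,\dots,\omega_{j-1}$, so

$$
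\Pr\{|x_j-z_j|\le3kR^{-j}\}\le\frac{6k+1}{R}\le\frac1{10k}.
$$

With probability at least $9/10$, none of these $k$ events occurs. In that case (10) shows that the simulated run coincides with the true run, and $x_k\ne z_k$. Averaging over the random bits and then fixing the instance completes the proof. ∎
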